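\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ud}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\osc}{\mathrm{osc}}

\begin{document}

\title[Non-unique continuation for the energy supercritical NLS]{Non-unique continuation after blowup from smooth data for the focusing energy supercritical nonlinear Schr\"odinger equation}
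\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\[
i\partial_t\psi+\Delta\psi+|\psi|^{2p}\psi=0,\qquad p\in\mathbb N^\ast,
\]
in the energy supercritical range below the Joseph--Lundgren exponent. This range contains every energy supercritical odd power in dimensions $3\le d\le10$. We prove that smooth data do not determine the solution beyond its first singularity. There is a radial $\psi_0\in C_c^\infty(\R^d)$ with a continuum of solutions, all continuous in time in $H^s$ for every $s<s_c$, and all conserving mass and energy. They agree with the classical solution until it blows up and separate immediately afterwards. Smooth data with this property are dense in the energy space. The proof matches one backward self-similar profile with arbitrarily many unstable forward profiles, and then carries a finite energy perturbation through the singular time.
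\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $d\geq3$ and $p\in\mathbb N^\ast$. This paper concerns the Cauchy problem
\begin{equation}\label{NLS}
i\partial_t\psi+\Delta\psi+N(\psi)=0,\qquad N(\psi)=|\psi|^{2p}\psi,\qquad \psi|_{t=0}=\psi_0,
\end{equation}
on $\R^d$. Its mass and energy are
\[
M(\psi)=\int|\psi|^2\ud x,\qquad E(\psi)=\frac12\int|\nabla\psi|^2\ud x-\frac1{2p+2}\int|\psi|^{2p+2}\ud x.
\]
The map $\psi\mapsto\lambda^{1/p}\psi(\lambda^2t,\lambda x)$ preserves the equation and the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac1p$. In the energy supercritical case $s_c>1$, the space $H^s$ embeds in the energy space $H^1\cap L^{2p+2}$ for $s<s_c$ close to $s_c$.

A datum $\psi_0\in C_c^\infty$ has a unique maximal classical solution, which is continuous in every $H^k$. It persists as long as $\int\|\psi(t)\|_{L^\infty}^{2p}\ud t$ is finite. The same quantity governs uniqueness. By Gronwall's inequality in $L^2$,
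\begin{equation}\label{U}
\text{two solutions in $C(I;L^2)\cap L^{2p}(I;L^\infty)$ that agree at one time agree on $I$.}
\end{equation}
To go past the classical lifespan we use the following notion. An \emph{energy solution} on $I=[0,T']$ is a function $\psi\in C(I;H^1\cap L^{2p+2})$ such that $N(\psi)\in L^1(I;H^1)$,
\begin{equation}\label{duhamel}
\psi(t)=e^{it\Delta}\psi_0+i\int_0^te^{i(t-t')\Delta}N(\psi(t'))\ud t',
\end{equation}
and $M(\psi(t))$ and $E(\psi(t))$ are constant on $I$.

Two stationary solutions play a role. The first is the singular solution
\[
\Phi(r)=c_\infty r^{-\frac1p},\qquad c_\infty^{2p}=\tfrac1p\big(d-2-\tfrac1p\big).
\]
The second is the smooth radial solution $Q$ of $\Delta Q+Q^{2p+1}=0$ with $Q(0)=1$. For $s_c>1$ it is positive, $Q/\Phi\to1$ and $r(Q/\Phi)'\to0$ at infinity \cite{JL,QS}. Put $\alpha=s_c-1$. The function $r^{\lambda}\Phi$ solves the stationary equation linearized at $\Phi$ when $\lambda$ is a root of
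\[
P(\lambda)=\lambda^2+2\alpha\lambda+2pc_\infty^{2p}.
\]
Our standing assumption is
\begin{equation}\label{H}\tag{H}
d\geq3,\qquad p\in\mathbb N^\ast,\qquad 1<s_c<2+\sqrt{d-1}.
\end{equation}
This says that $1+\frac4{d-2}<2p+1<p_{JL}(d)$, where $p_{JL}$ is the Joseph--Lundgren exponent. The upper bound is automatic for $d\le10$. It is equivalent to $(2p+1)c_\infty^{2p}>\frac{(d-2)^2}4$, and also to the roots of $P$ being nonreal:
\[
\lambda_\pm=-\alpha\pm i\beta,\qquad \beta=\sqrt{d-1-(\alpha-1)^2}>0.
\]

\subsection{Previous results}
Above the Joseph--Lundgren exponent, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions that blow up by concentrating $Q$ at quantized rates. X.~Li \cite{Li1} recently obtained a continuum of such rates; see \cite{Li2} for several bubbles. Self-similar blowup is known near the mass critical exponent \cite{BMR}, and in some further cases by computer assisted proofs \cite{DF,DS}. For the defocusing energy supercritical equation, blowup was discovered in \cite{MRRS}, and self-similar examples appear in \cite{BCGS}.

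The solutions in \cite{MRR,Li1} stay bounded in $\dot H^s$ for $1\le s<s_c$, and the profile that \cite{Li1} identifies at the blowup time behaves like $|x|^{-1/p}$ near the origin. Such a singularity has finite energy. Nothing in the conservation laws forces the evolution to stop there. This raises a basic question: \emph{can a smooth solution be continued in the energy space after it blows up, and is the continuation determined by the data?}

Uniqueness is known in several neighbouring situations. Unconditional uniqueness holds in many cases at or above the scaling regularity \cite{Ka,CSZ}. For defocusing equations, Struwe \cite{St} proved that a weak solution satisfying the energy inequality agrees with a smooth solution while the latter exists, and uniqueness of weak solutions in the energy critical case is treated in \cite{CHS}. The examples of non-uniqueness in the literature lie outside the energy space. In the mass critical case, Merle \cite{Me} showed that the minimal mass blowup solution has a circle of continuations. There all the mass concentrates, so continuity in $L^2$ fails; see also \cite{Ta}. The generalized solutions of Christ \cite{Ch} have negative regularity.

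The parabolic theory is much more complete, and it supplies the scheme we follow. For the supercritical heat equation, Galaktionov and V\'azquez \cite{GV} continued a backward self-similar solution by a forward one. Fila and Mizoguchi \cite{FM} proved that continuation can be non-unique. Souplet and Weissler \cite{SW} found several forward profiles with the same data near $\Phi$. The same scheme appears for geometric flows \cite{BB,AK}. Jia and \v Sver\'ak \cite{JS} proposed unstable forward profiles as a source of non-uniqueness from \emph{singular} data, and this was carried out for the heat equation in \cite{GHLL}. The parabolic arguments rely on smoothing, and often on comparison. Neither is available for \eqref{NLS}.

\subsection{Main result}
The first part of the question has a positive answer for the solutions below, and the second has a negative one.

\begin{theorem}[Non-unique continuation from smooth data]\label{main}
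Assume \eqref{H} and let $J\in\mathbb N^\ast$. There exist a radial $\psi_0\in C_c^\infty(\R^d)$, a time $T>0$, and radial energy solutions
\[
\psi_{j,\theta},\qquad 1\le j\le J,\quad 0\le\theta\le1,
\]
of \eqref{NLS} on $[0,2T]$, all with initial datum $\psi_0$. There are also $a\in\frac1p+i\R$ and nonzero smooth radial functions $F,G_1,\dots,G_J$, with the numbers $|G_j(0)|$ distinct, such that the following holds with $\ell(t)=\sqrt{2|t-T|}$.

\smallskip\noindent
{\rm (i) Regularity.} Each $\psi=\psi_{j,\theta}$ satisfies, for all $0\le s<s_c$ and $1\le q<2p$,
\[
\psi\in C([0,2T];H^s)\cap L^q([0,2T];L^\infty),\qquad N(\psi)\in L^1([0,2T];H^s).
\]

\noindent
{\rm (ii) Blowup.} On $[0,T)$ all the $\psi_{j,\theta}$ equal the classical solution. It blows up at time $T$, and
\[
\ell(t)^a\psi(t,\ell(t)\,\cdot)\to F\quad\text{in }L^2_{\rm loc},\qquad t\uparrow T.
\]

\noindent
{\rm (iii) Branching.} Each $\psi_{j,\theta}$ belongs to $L^{2p}_{\rm loc}((T,2T];L^\infty)$, and
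\[
\ell(t)^a\psi_{j,\theta}(t,\ell(t)\,\cdot)\to G_j\quad\text{in }L^2_{\rm loc},\qquad t\downarrow T.
\]
For every $t\in(T,2T]$ the functions $\psi_{j,\theta}(t)$ are pairwise distinct.

\smallskip\noindent
If radial symmetry is dropped, the data $\psi_0\in C_c^\infty$ for which this holds are dense in $H^s$ for every $s<s_c$, and hence in the energy space.
\end{theorem}

\noindent{\em Comments on Theorem \ref{main}.}

\smallskip\noindent{\em 1. On the class of solutions.}
The conservation laws do not select a continuation, and neither does radial symmetry. By \eqref{U}, the restriction $q<2p$ in (i) is optimal. Each branch lies in the uniqueness class of \eqref{U} on compact time intervals not containing $T$, so determinism fails at one instant only. To our knowledge, these are the first smooth data for which a nonlinear Schr\"odinger equation is shown to have more than one solution in the energy space.

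\smallskip\noindent{\em 2. Finite codimension.}
By Proposition \ref{before}, every small $C_c^\infty$ perturbation of $\psi_0$ can be corrected within a fixed finite dimensional space so that the conclusion persists.

\smallskip\noindent{\em 3. On the assumption.}
The range \eqref{H} includes the septic equation on $\R^3$, the quintic equation on $\R^4$ and the cubic equation on $\R^5$. It is complementary to the range of \cite{MRR,Li1}. We use $\beta\ne0$ three times: to find $F$, to find the $G_j$, and to prove their instability. For $d\geq11$ and any $p\in\mathbb N^\ast$, the case $d=10$ gives non-uniqueness from smooth data on $\R^{10}\times\mathbb T^{d-10}$.

\smallskip\noindent{\em 4. What is not proved.}
We do not treat $2p+1\geq p_{JL}$ on $\R^d$, nor the defocusing equation. We do not prove that the branches are $C^\infty$ after time $T$, or that they are global.

\subsection{Strategy of the proof}
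Translate the singular time to $t=0$, and put $\ell=\sqrt{2|t|}$ and $a=\frac1p+i\omega$. For radial $F$, the function $\ell^{-a}F(x/\ell)$ solves the equation for $t<0$ if and only if
\begin{equation}\label{back}
\Delta F+i(r\partial_r+a)F+N(F)=0 .
\end{equation}
Likewise $\ell^{-a}G(x/\ell)$ is a solution for $t>0$ if and only if
\begin{equation}\label{forw}
\Delta G-i(r\partial_r+a)G+N(G)=0 .
\end{equation}
We speak of \emph{backward} and \emph{forward profiles} with exponent $a$. Complex conjugation exchanges the two kinds and replaces $a$ by $\bar a$.

A smooth profile $F$ of either kind is \emph{admissible with coefficient $c$} if $r^aF(r)\to c$ as $r\to\infty$ and $F=F^{\reg}+F^{\osc}$, where
\begin{equation}\label{adm}
|\nabla^kF^{\reg}|\lesssim\langle r\rangle^{-\frac1p-k},\qquad |\nabla^kF^{\osc}|\lesssim\langle r\rangle^{-\frac1p-2s_c+k},\qquad 0\le k\le d.
\end{equation}
It is \emph{non-oscillatory} if one can take $F^{\osc}=0$. For an admissible profile, dominated convergence gives
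\begin{equation}\label{trace}
\ell^{-a}F(x/\ell)\to c|x|^{-a}\quad\text{in }\mathcal S'(\R^d),\qquad \ell\to0.
\end{equation}

Near a forward profile $G$ we write
\begin{equation}\label{simvar}
\psi(t,x)=\ell^{-a}(G+z)(\tau,y),\qquad \tau=\log\ell,\quad y=x/\ell.
\end{equation}
The equation becomes
\begin{equation}\label{eqz}
\partial_\tau z=\cL z+\cN(z),\qquad \cL=i\Delta+a+y\cdot\nabla+\cV,
\end{equation}
where
\[
\cV z=i\big((p+1)|G|^{2p}z+p|G|^{2p-2}G^2\bar z\big),\qquad \cN(z)=i\big(N(G+z)-N(G)\big)-\cV z.
\]
These operators are real linear, and spectral notions always refer to their complexifications. Let $S(\tau)$ be the group generated by $\cL$. We call $G$ \emph{unstable} if there are $\sigma\in\C$ with $\Re\sigma>1$ and a nonzero continuous real linear map $\Lambda:L^2_{\rm rad}\to\C$ such that $\Lambda S(\tau)=e^{\sigma\tau}\Lambda$.

The first half of the paper proves the following statement.

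\begin{proposition}\label{profiles}
Assume \eqref{H} and let $J\in\mathbb N^\ast$. There exist a non-oscillatory admissible backward profile $F$ and unstable admissible forward profiles $G_1,\dots,G_J$, all with the same exponent $a$ and the same coefficient $c\neq0$. The numbers $|G_j(0)|$ are distinct.
\end{proposition}

All these profiles are a concentrated copy of $Q$ near the origin and are close to $\Phi$ elsewhere. Section \ref{inner} treats the region $r\le1$, Section \ref{remote} the region $r\geq1$, and Section \ref{matching} matches them. Matching along the spiral generated by $\lambda_\pm$ is a method known for the wave and heat equations \cite{BMW,CRS}. Here the profile is complex valued, the frequency $\omega$ is an additional unknown, and the linearization at $\Phi$ is the coupled system that also governs the self-similar region of \cite{Li1}. We solve it by hypergeometric functions. The instability of $G_j$ is inherited from that of $Q$, since the self-similar drift is slow on the scale of the core. This idea comes from \cite{Vi,ABC}.

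The second half passes to finite energy. Section \ref{linear} proves exponential dichotomies for $S(\tau)$ in Sobolev spaces slightly above $s_c$. In Section \ref{exact} we cut off $F$ and correct it in finitely many directions, as in \cite{LiZ,BCGS}. The resulting solution reaches $c|x|^{-a}+w_0$ at time $0$. We cannot prescribe $w_0$, and we only know that it is slightly more regular than critical. We therefore show that \emph{every} small $w_0$ of this regularity can be continued along each $G_j$, with the unstable directions left free.

\section{Profiles in the inner region}\label{inner}

\subsection{General scheme}
For $\mu>0$ and $\omega\in\R$, let $F_{\mu,\omega}$ be the maximal solution of \eqref{back} with $F(0)=\mu^{-1/p}$ and $F'(0)=0$. The usual Volterra equation shows that it is a smooth radial function and depends continuously on $(\mu,\omega)$. The function $\tilde F(\rho)=\mu^{1/p}F_{\mu,\omega}(\mu\rho)$ solves $\Delta\tilde F+i\mu^2(\rho\partial_\rho+a)\tilde F+N(\tilde F)=0$. Hence
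\begin{equation}\label{core}
\mu^{\frac1p}F_{\mu,\omega}(\mu\,\cdot)\to Q\quad\text{in $C^1$ on compact sets as $\mu\to0$, uniformly for $|\omega|\le1$.}
\end{equation}

Where $F\neq0$ write $F=\Phi e^{W}$ with $W=f+ig$, and put $D=r\partial_r$. Equation \eqref{back} becomes
\begin{equation}\label{eqW}
D^2W+(DW)^2+2\alpha DW+c_\infty^{2p}(e^{2pf}-1)+ir^2(DW+i\omega)=0.
\end{equation}
With $h=Dg$ and $Y=(f,Df,h)\in\R^3$, this has the form
\begin{equation}\label{eqY}
DY=(A_0+r^2A_1)Y+\omega r^2e_2+\mathcal Q(Y).
\end{equation}
Here $A_0,A_1$ are constant matrices, and $\mathcal Q(Y)=O(|Y|^2)$ is smooth and independent of $r$ and $\omega$. Dropping $\mathcal Q$ gives the linear system
\begin{equation}\label{lin}
P(D)f=r^2(h+\omega),\qquad (D+2\alpha)h=-r^2Df.
\end{equation}
The eigenvalues of $A_0$ are $\lambda_+,\lambda_-,-2\alpha$. By Gronwall's inequality, the propagator $\mathcal U$ of \eqref{lin} with $\omega=0$ satisfies
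\begin{equation}\label{prop}
\|\mathcal U(r,r')\|\le C(r'/r)^\alpha,\qquad 0<r'\le r\le1.
\end{equation}

The vector $Y_Q$ associated with $Q$ is a nonzero solution of $DY=A_0Y+\mathcal Q(Y)$. It lies in the plane $h=0$ and tends to $0$. On that plane $A_0$ has the eigenvalues $\lambda_\pm$, so $D\log|Y_Q|=-\alpha+O(|Y_Q|)$ for a suitable Euclidean norm. Thus $|Y_Q|$ is comparable to $\rho^{-\alpha}$ at infinity, and variation of constants gives
\begin{equation}\label{tailQ}
Y_Q(\rho)=\Re\big(\kappa\rho^{\lambda_+}(1,\lambda_+,0)\big)+O(\rho^{-2\alpha}),\qquad\kappa\in\C\setminus\{0\}.
\end{equation}

\subsection{Analysis of the linear system}
We say that a function is \emph{free of oscillations} if it equals a polynomial in $r^{-2}$ up to $o(r^{-2s_c})$ as $r\to\infty$.

\begin{lemma}\label{lemlin}
System \eqref{lin} has a complex solution $Y_+$ with $\omega=0$ and a real solution $Y_0$ with $\omega=1$ such that
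\[
Y_+=r^{\lambda_+}\big((1,\lambda_+,0)+O(r^2)\big),\qquad Y_0=O(r^2),\qquad r\to0.
\]
Their first components $f_+,f_0$ have the following properties.

{\rm (i)} $f_+(r)$ has a limit $m\neq0$ as $r\to\infty$.

{\rm (ii)} Neither $f_0$ nor any $\Re(\xi f_+)$ with $\xi\in\C\setminus\{0\}$ is free of oscillations.
\end{lemma}

\begin{proof}
System \eqref{lin} is equivalent to $h=r^{-2}P(D)f-\omega$ together with
\[
(D+2\alpha-2)P(D)f+r^4Df=2\alpha\omega r^2 .
\]
Inserting power series and using $\lambda_++\lambda_-=-2\alpha$, we find the solutions
\begin{align*}
f_+&=r^{\lambda_+}\,{}_1F_2\Big(\frac{\lambda_+}4;\,1+\frac{\lambda_+-\lambda_-}4,\frac{2-\lambda_-}4;\,-\frac{r^4}{16}\Big),\\
f_0&=\frac{r^2}{P(2)}\,{}_2F_3\Big(1,\frac12;\,1+\frac\alpha2,\frac{6-\lambda_+}4,\frac{6-\lambda_-}4;\,-\frac{r^4}{16}\Big).
\end{align*}
They have the stated behaviour at the origin.

We recall the expansion \cite[\S16.11]{DLMF}. Suppose that no parameter $\mathsf a_i,\mathsf b_j$ is a nonpositive integer and that the $\mathsf a_i$ are distinct modulo $\mathbb Z$. Put $\nu=\frac12+\sum\mathsf a_i-\sum\mathsf b_j$. As $x\to+\infty$,
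\[
\frac{\prod\Gamma(\mathsf a_i)}{\prod\Gamma(\mathsf b_j)}\,{}_{n-1}F_n(\mathsf a;\mathsf b;-x)\sim\sum_i\sum_{k\geq0}h_{i,k}x^{-\mathsf a_i-k}+\frac{x^{\nu/2}}{\sqrt\pi}\Big(\cos\big(2\sqrt x+\tfrac{\pi\nu}2\big)+O(x^{-\frac12})\Big).
\]
For $n=2$ one has $h_{1,0}=\Gamma(\mathsf a_1)/\big(\Gamma(\mathsf b_1-\mathsf a_1)\Gamma(\mathsf b_2-\mathsf a_1)\big)$.

The hypotheses hold in both cases because $\lambda_\pm\notin\R$. We have $\nu=\frac{\lambda_-}2-1$ for $f_+$ and $\nu=-2-\alpha$ for $f_0$. So each of the two functions equals a polynomial in $r^{-2}$ plus
\[
Cr^{-2s_c}\cos\big(\tfrac{r^2}2+\vartheta\big)+o(r^{-2s_c}),\qquad C\ne0,\quad\vartheta=\tfrac{\pi\nu}2 .
\]
For $f_+$ the constant term of the polynomial is
\[
m=2^{\lambda_+}\frac{\Gamma(1+\frac{\lambda_+-\lambda_-}4)\,\Gamma(\frac{2-\lambda_-}4)}{\Gamma(1-\frac{\lambda_-}4)\,\Gamma(\frac{s_c}2)}\neq0 .
\]
This proves (i), and (ii) for $f_0$. In $\Re(\xi f_+)$, the coefficient of $r^{-2s_c}e^{ir^2/2}$ is
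\[
\tfrac14\big(\xi Ce^{i\vartheta}+\overline{\xi Ce^{-i\vartheta}}\big).
\]
Since $\Im\vartheta=-\pi\beta/4\ne0$, the two summands have different moduli when $\xi\ne0$. The coefficient is therefore nonzero.
\end{proof}

\subsection{Estimate of the regular profiles}
\begin{lemma}\label{leminner}
There are $L_0,\mu_0,\omega_0>0$ such that, for $0<\mu\le\mu_0$ and $|\omega|\le\omega_0$, the profile $F_{\mu,\omega}$ exists on $[0,1]$. On $[L_0\mu,1]$ it does not vanish and $|f|\le1$. As $\mu\to0$, uniformly for $|\omega|\le\omega_0$,
\begin{equation}\label{Y1}
Y(1)=\Re\big(\kappa\mu^{-\lambda_+}Y_+(1)\big)+\omega Y_0(1)+o(\mu^\alpha)+O(\omega^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix a large $L$, and set $r_0=L\mu$ and $Z=Y-\omega Y_0$. By \eqref{core}, \eqref{tailQ} and Lemma \ref{lemlin}, for $\mu$ small in terms of $L$,
\begin{equation}\label{Z0}
Z(r_0)=\Re\big(\kappa\mu^{-\lambda_+}Y_+(r_0)\big)+O(L^{-2\alpha}).
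\end{equation}
In particular $|Z(r_0)|\lesssim L^{-\alpha}$. Here and below, constants are independent of $L$. We have
\[
Z(r)=\mathcal U(r,r_0)Z(r_0)+\int_{r_0}^r\mathcal U(r,r')\mathcal Q(Y(r'))\frac{\ud r'}{r'},\qquad |\mathcal Q(Y)|\lesssim|Z|^2+\omega^2,
\]
as long as $|Y|\le1$. Suppose that $|Z(r')|\le C_1\big((\mu/r')^\alpha+\omega^2\big)$ on $[r_0,r]$. By \eqref{prop}, the first term is $O((\mu/r)^\alpha)$, and the integral is
\begin{equation}\label{Zint}
O\big(C_1^2L^{-\alpha}(\mu/r)^\alpha+(1+C_1^2\omega^2)\omega^2\big).
\end{equation}
Choose $C_1$ large, then $L\geq L_0$ large and $\omega_0$ small. The assumed bound improves, so it holds on $[r_0,1]$. This proves the first assertions. By \eqref{prop}, \eqref{Z0} and \eqref{Zint},
\[
Z(1)=\Re\big(\kappa\mu^{-\lambda_+}Y_+(1)\big)+O(L^{-\alpha}\mu^\alpha+\omega^2).
\]
As $L$ is arbitrarily large, \eqref{Y1} follows.
\end{proof}

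\section{Profiles in the remote region}\label{remote}

We parametrize all small solutions of \eqref{eqY} on $[1,\infty)$ by their behaviour at infinity.

\begin{lemma}\label{lemremote}
There are a neighbourhood $\mathcal O$ of $0$ in $\R^3\times\R$ and $C^1$ maps $f_\infty:\mathcal O\to\R$ and $B:\mathcal O\to\C$, vanishing at $0$, with the following properties.

{\rm (i)} If $(Y(1),\omega)\in\mathcal O$, the solution of \eqref{eqY} exists on $[1,\infty)$ and $|f|\le1$ there. On this interval $F=\Phi e^W$ satisfies \eqref{adm}, and $r^aF\to c$ with $|c|=c_\infty e^{f_\infty}$. If $B=0$, one can take $F^{\osc}=0$.

{\rm (ii)} If $(Y,\omega)$ is a real solution of \eqref{lin}, then $\mathrm df_\infty(0)(Y(1),\omega)=\lim_{r\to\infty}f$. If $\mathrm dB(0)(Y(1),\omega)=0$, then $f$ is free of oscillations.
\end{lemma}

\begin{proof}
{\bf Step 1. Approximate solution.}
With $\zeta=DW+i\omega$, equation \eqref{eqW} reads
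\begin{equation}\label{eqzeta}
Df=\Re\zeta,\qquad D\zeta+(ir^2+2\alpha-2i\omega)\zeta=-\zeta^2+\omega^2+2i\alpha\omega-c_\infty^{2p}(e^{2pf}-1).
\end{equation}
Given $(f_\infty,\omega)$, put
\[
\zeta^{ap}=\sum_{k=1}^d\zeta_kr^{-2k},\qquad W^{ap}=-\sum_{k=1}^d\frac{\zeta_k}{2k}r^{-2k},\qquad f^{ap}=f_\infty+\Re W^{ap}.
\]
The first equation in \eqref{eqzeta} holds exactly. In the second, the coefficient of $r^{-2k}$ determines $\zeta_{k+1}$ from $f_\infty,\omega,\zeta_1,\dots,\zeta_k$, for $0\le k<d$. The $\zeta_k$ are smooth in $(f_\infty,\omega)$ and vanish at $(0,0)$. The remaining error has the form $r^{-2d}\mathsf e(f_\infty,\omega,r^{-2})$, with $\mathsf e$ smooth and $\mathsf e(0,0,\cdot)=0$.

{\bf Step 2. Correction.}
Write $f=f^{ap}+\tilde f$ and $\zeta=\zeta^{ap}+\tilde\zeta$. We must solve $D\tilde f=\Re\tilde\zeta$ and
\begin{equation}\label{eqtilde}
D\tilde\zeta+(ir^2+2\alpha-2i\omega)\tilde\zeta=\mathcal R:=-(2\zeta^{ap}+\tilde\zeta)\tilde\zeta-c_\infty^{2p}e^{2pf^{ap}}(e^{2p\tilde f}-1)+r^{-2d}\mathsf e.
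\end{equation}
Equation \eqref{eqtilde} implies
\begin{equation}\label{ibp}
D(ir^{-2}\tilde\zeta)=\tilde\zeta+ir^{-2}\mathcal R_1,\qquad\mathcal R_1=\mathcal R-(2\alpha+2-2i\omega)\tilde\zeta.
\end{equation}
Introduce unknowns $u,v$ by
\[
\tilde\zeta=\mathcal Eu,\qquad\tilde f=\Re(ir^{-2}\tilde\zeta)+r^{-2\alpha-1}v,\qquad\mathcal E=e^{-ir^2/2}r^{-2\alpha+2i\omega}.
\]
By \eqref{ibp}, it suffices to solve, for a given $B\in\C$,
\begin{equation}\label{fp}
u(r)=B-\int_r^\infty\mathcal E^{-1}\mathcal R\,\frac{\ud r'}{r'},\qquad v(r)=-r^{2\alpha+1}\int_r^\infty r'^{-2}\Im\mathcal R_1\,\frac{\ud r'}{r'}.
\end{equation}
Let $\eta=\min(1,2\alpha)$. For $|u|+|v|\le1$ and small parameters,
\begin{equation}\label{Rbound}
|\mathcal R|\lesssim r^{-2\alpha-\eta}(|u|+|v|)+r^{-2d}(|f_\infty|+|\omega|),\qquad|\mathcal R_1|\lesssim|\mathcal R|+r^{-2\alpha}|u|,
\end{equation}
and the corresponding Lipschitz bounds hold. So for a large fixed $R$, \eqref{fp} is a contraction on a small ball of bounded continuous functions on $[R,\infty)$. Differentiation in $\omega$ only produces logarithmic factors, which the gain $r^{-\eta}$ absorbs. Hence the solution is $C^1$ in $(f_\infty,B,\omega)$. It vanishes when the parameters do, so for small parameters it extends to $[1,\infty)$ with $|f|\le1$.

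Suppose $B=0$. By \eqref{fp} and \eqref{Rbound}, a bound $|u|+|v|\lesssim r^{-\gamma}$ improves to $|u|+|v|\lesssim r^{-\gamma-\eta}+r^{2\alpha-2d}$. After finitely many steps,
\begin{equation}\label{B0}
|\tilde f|+|\tilde\zeta|\lesssim r^{-2d}\qquad\text{if }B=0.
\end{equation}

{\bf Step 3. Coordinates.}
The derivative of this family at $0$ in a direction $(\dot f_\infty,\dot B,\dot\omega)$ is a solution of \eqref{lin} with parameter $\dot\omega$. It satisfies the linearization of \eqref{fp}, so $\dot f\to\dot f_\infty$ and $\mathcal E^{-1}(\dot\zeta-\dot\zeta^{ap})\to\dot B$. If this solution vanishes and $\dot\omega=0$, then $\dot f_\infty=0$, hence $\dot\zeta^{ap}=0$, hence $\dot B=0$. Thus $(f_\infty,B,\omega)\mapsto(Y(1),\omega)$ is a local $C^1$ diffeomorphism of $\R^4$. Its inverse defines the maps $f_\infty$ and $B$. The proof of \eqref{B0} also applies to the linearized equations, and $2d>2s_c$. This gives (ii).

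{\bf Step 4. Derivative bounds.}
Let $\tilde W=-\int_r^\infty\tilde\zeta\ud r'/r'$. Then $F=c\,r^{-a}e^{W^{ap}+\tilde W}$ with $|c|=c_\infty e^{f_\infty}$. Identity \eqref{ibp} gives $\tilde W=O(r^{-2\alpha-2})=O(r^{-2s_c})$. Differentiating \eqref{eqtilde} repeatedly gives $\partial_r^k\tilde\zeta=O(r^{k-2\alpha})$, so $\partial_r^k\tilde W=O(r^{k-2s_c})$. Therefore \eqref{adm} holds with $F^{\reg}=c\,r^{-a}e^{W^{ap}}$. If $B=0$, the same argument and \eqref{B0} give $\partial_r^k\tilde W=O(r^{k-2d})$, which is $O(r^{-k})$ for $k\le d$. In that case we may take $F^{\reg}=F$.
\end{proof}

\section{Profiles in the whole space}\label{matching}

By Lemmas \ref{leminner} and \ref{lemremote}, $F_{\mu,\omega}$ is an admissible backward profile whenever $\mu$ and $|\omega|$ are small. Moreover $|F_{\mu,\omega}|\le Cr^{-1/p}$ for $r\geq L_0\mu$. Together with \eqref{core}, this gives
\begin{equation}\label{unif}
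\mu^{\frac1p}F_{\mu,\omega}(\mu\,\cdot)\to Q\quad\text{uniformly on $\R^d$ as }(\mu,\omega)\to(0,0).
\end{equation}

\subsection{Instability of the forward profiles}
\begin{lemma}\label{leminst}
If $\mu$ and $|\omega|$ are small enough, the forward profile $G=\overline{F_{\mu,-\omega}}$ is unstable.
\end{lemma}

\begin{proof}
All functions in this proof are radial. In the variable $\rho=|y|/\mu$, the operator $\mu^2\cL$ becomes
\[
\cL_\mu=\mathcal A_\mu+\cV_\mu,\qquad\mathcal A_\mu=i\Delta+\mu^2(a+\rho\partial_\rho),
\]
where $\cV_\mu$ is built from $\mu^{1/p}G(\mu\,\cdot)$. Let $\mathcal A_0=i\Delta$, let $\cV_0$ be built from $Q$, and let $\cL_0=\mathcal A_0+\cV_0$. By \eqref{unif}, $\cV_\mu\to\cV_0$ in operator norm on $L^2$.

{\bf Step 1. The operator $\cL_0$ has a positive eigenvalue.}
This is a version of the criterion of Grillakis \cite{Gr}. For real $f,g$ we have $\cL_0(f+ig)=L_-g-iL_+f$, where
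\[
L_-=-\Delta-Q^{2p},\qquad L_+=L_--V^2,\qquad V=\sqrt{2p}\,Q^p.
\]
Since $L_-Q=0$ and $Q>0$, we have $\langle L_-u,u\rangle\geq\int Q^2|\nabla(u/Q)|^2$ for $u\in H^2$. So $L_-\geq0$, and its kernel is trivial because $Q\notin L^2$. By \eqref{H}, $r^2(2p+1)Q^{2p}$ tends to a limit larger than the Hardy constant $\frac{(d-2)^2}4$. Hence there is a real $\phi\in C_c^\infty$ with $\langle L_-\phi,\phi\rangle<\|V\phi\|_{L^2}^2$.

For $\sigma>0$, the operator $\mathsf B_\sigma=VL_-(L_-^2+\sigma^2)^{-1}V$ is compact and nonnegative. Its norm is continuous in $\sigma$ and tends to $0$ as $\sigma\to\infty$. Monotone convergence and the Cauchy--Schwarz inequality give
\[
\lim_{\sigma\to0}\langle\mathsf B_\sigma V\phi,V\phi\rangle=\|L_-^{-1/2}V^2\phi\|_{L^2}^2\geq\frac{\|V\phi\|_{L^2}^4}{\langle L_-\phi,\phi\rangle}>\|V\phi\|_{L^2}^2,
\]
where the limit may be infinite. So $\mathsf B_{\sigma_0}h=h$ for some $\sigma_0>0$ and some real $h\ne0$. Set
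\[
f=L_-(L_-^2+\sigma_0^2)^{-1}Vh,\qquad g=\sigma_0(L_-^2+\sigma_0^2)^{-1}Vh.
\]
Then $Vf=h$, $L_-g=\sigma_0f$ and $L_+f=-\sigma_0g$. Thus $\sigma_0$ is an eigenvalue of $\cL_0$.

{\bf Step 2. Persistence.}
The operator $\mathcal A_\mu$ generates a contraction semigroup on $L^2$. For $\Re\sigma>0$ we may therefore define the analytic family
\[
\mathsf K_\mu(\sigma)=\cV_\mu(\sigma-\mathcal A_\mu)^{-1},\qquad\text{so that}\qquad\sigma-\cL_\mu=(I-\mathsf K_\mu(\sigma))(\sigma-\mathcal A_\mu).
\]
By interior elliptic regularity, $(\sigma-\mathcal A_\mu)^{-1}$ is bounded from $L^2$ to $L^2\cap H^2_{\rm loc}$, uniformly in $\mu$ and locally uniformly in $\sigma$. The potentials vanish at infinity, so $\mathsf K_\mu(\sigma)$ is compact.

Let $(\mu_n,\omega_n)\to0$, $\sigma_n\to\sigma$ and $f_n\rightharpoonup f$ in $L^2$. Every weak limit $u$ of $(\sigma_n-\mathcal A_{\mu_n})^{-1}f_n$ solves $(\sigma-\mathcal A_0)u=f$, and the convergence is strong in $L^2_{\rm loc}$. Hence $\mathsf K_{\mu_n}(\sigma_n)f_n\to\mathsf K_0(\sigma)f$ in $L^2$. It follows that $\mathsf K_\mu\to\mathsf K_0$ in operator norm, locally uniformly in $\sigma$.

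By the analytic Fredholm theorem, $I-\mathsf K_0$ is invertible on the boundary of some closed disc centred at $\sigma_0$ with radius less than $\sigma_0/2$. So $(I-\mathsf K_\mu)^{-1}$ is uniformly bounded on this circle. Suppose $I-\mathsf K_\mu$ were invertible on the whole disc along a sequence of parameters tending to $0$. The maximum principle would then bound $(I-\mathsf K_\mu(\sigma_0))^{-1}$ uniformly, and $I-\mathsf K_0(\sigma_0)$ would be invertible. This contradicts Step 1.

Thus for small parameters there is $\sigma_\mu$ in the disc such that $I-\mathsf K_\mu(\sigma_\mu)$ is not invertible. By the Fredholm alternative, a nonzero functional $\Lambda$ annihilates the range of $\sigma_\mu-\cL_\mu$. Undoing the scaling gives instability with $\sigma=\sigma_\mu/\mu^2$.
\end{proof}

\subsection{Proof of Proposition \ref{profiles}}
Write $f_\infty(\mu,\omega)$ and $B(\mu,\omega)$ for the quantities that Lemma \ref{lemremote} attaches to $F_{\mu,\omega}$. They are continuous and tend to $0$ as $(\mu,\omega)\to0$.

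{\bf Step 1. The backward profile.}
Define
\[
\mathcal T\xi=\mathrm dB(0)\big(\Re(\xi Y_+(1)),0\big),\qquad \mathsf t=\mathrm dB(0)(Y_0(1),1).
\]
By Lemmas \ref{lemlin}(ii) and \ref{lemremote}(ii), $\mathcal T$ is a real linear bijection of $\C$ and $\mathsf t\ne0$. By \eqref{Y1},
\[
\frac{\mathcal T^{-1}B(\mu,\omega)}{\mathcal T^{-1}\mathsf t}=\kappa'\mu^{\alpha-i\beta}+\omega+o(\mu^\alpha+|\omega|),\qquad\kappa'=\frac\kappa{\mathcal T^{-1}\mathsf t}\ne0.
\]
Use the coordinates $\vartheta=\arg\kappa'-\beta\log\mu$ and $x=\omega/(|\kappa'|\mu^\alpha)$. On the rectangle $|\vartheta-2\pi n|\le\frac\pi2$, $|x|\le2$, the right side equals
\[
|\kappa'|\mu^\alpha\big(e^{i\vartheta}+x+o(1)\big),\qquad n\to\infty.
\]
Its imaginary part has opposite signs on the sides $\vartheta=2\pi n\pm\frac\pi2$. Its real part has opposite signs on the sides $x=\pm2$. The Poincar\'e--Miranda theorem gives a zero for every large $n$. We obtain $(\mu_n,\omega_n)\to(0,0)$ such that $F_{\mu_n,\omega_n}$ is non-oscillatory.

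{\bf Step 2. The forward profiles.}
By \eqref{Y1} and Lemmas \ref{lemlin}(i) and \ref{lemremote}(ii),
\[
f_\infty(\mu,0)=\Re\big(m\kappa\mu^{\alpha-i\beta}\big)+o(\mu^\alpha).
\]
So there are $\nu_0>\nu_1>\dots>\nu_J>0$, with $\nu_0$ as small as Lemma \ref{leminst} requires, at which $f_\infty(\cdot,0)$ is nonzero with alternating signs. Fix $n$ so large that the numbers
\[
f_\infty(\nu_j,-\omega_n)-f_\infty(\mu_n,\omega_n),\qquad 0\le j\le J,
\]
also alternate in sign, and that Lemma \ref{leminst} applies to $\omega_n$. By continuity there are $\mu^{(j)}\in(\nu_j,\nu_{j-1})$ with $f_\infty(\mu^{(j)},-\omega_n)=f_\infty(\mu_n,\omega_n)$.

Take $F=F_{\mu_n,\omega_n}$ and $a=\frac1p+i\omega_n$, and let $c$ be the coefficient of $F$. Each $\overline{F_{\mu^{(j)},-\omega_n}}$ is an unstable admissible forward profile with exponent $a$ and a coefficient of modulus $|c|$. Multiplying it by a constant phase gives a profile $G_j$ with coefficient $c$, which is still unstable. The numbers $|G_j(0)|=(\mu^{(j)})^{-1/p}$ are distinct. \qed

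\section{Linear estimates}\label{linear}

In this section $G$ is any admissible forward profile. Fix a radial $\chi\in C_c^\infty(\{|y|<2\})$ equal to $1$ on the unit ball, and put $\chi_R=\chi(\cdot/R)$. For $0\le s<\frac d2$ we regard $\dot H^s$ as a subspace of $L^{2d/(d-2s)}$. Set
\[
\delta=\frac1{8p},\qquad s_k=s_c+k\delta,\qquad\text{so that}\qquad 0<s_{-1}<s_3<\tfrac d2 .
\]
Let $f_\lo$ be the function with Fourier transform $\chi\hat f$, and $f_\hi=f-f_\lo$. For $s\in[s_1,s_3]$ define
\[
\|f\|_{\cH^s}=\|f_\lo\|_{\dot H^{s_3}}+\|f_\hi\|_{H^s},\qquad\cK^s=\dot H^{s_{-1}}\cap\dot H^s.
\]
Then $H^s\subset\cK^s\subset\cH^s$, and $\dot H^{s'}\subset\cH^s$ for $s\le s'\le s_3$. All derivatives of $f_\lo$ are bounded in $L^\infty$ by $C\|f\|_{\cH^s}$.

\subsection{Product estimates}
The oscillatory tail of $G$ need not belong to $\dot H^s$ for $s\geq s_c$. It is nevertheless a good multiplier.

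\begin{lemma}\label{lemprod}
Let $s\in[s_1,s_3]$.

{\rm (i)} $\|fg\|_{\cK^s}\lesssim\|f\|_{\cH^s}\big(\|g\|_{\cH^s}+\|g\|_{L^\infty}\big)+\|f\|_{L^\infty}\|g\|_{\cH^s}$.

{\rm (ii)} Multiplication by $G$ is bounded from $\cH^s$ to $\cK^s$. The norm of multiplication by $(1-\chi_R)G$ tends to $0$ as $R\to\infty$.

{\rm (iii)} $N(G)\in\cK^s$.
\end{lemma}

\begin{proof}
(i) The product law $\dot H^{s_3}\cdot\dot H^{s_3}\subset\dot H^{2s_3-d/2}=\dot H^{s_{-2}}$ holds by \cite[Chapter 2]{BCD}. It handles $f_\lo g_\lo$, whose frequencies are bounded. Low frequency factors are multipliers on $H^s$. For $f_\hi g_\hi$, use $\|fg\|_{H^s}\lesssim\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty}$.

(ii) If $\phi$ is supported in $\{|y|\le2\}$, then $\|\phi f\|_{H^{s_3}}\lesssim\|\phi\|_{C^d}\|f\|_{\dot H^{s_3}}$, by splitting $f=f_\lo+f_\hi$. Rescaling gives
\begin{equation}\label{loc}
\|\phi(\cdot/R)f\|_{\dot H^{s'}}\lesssim R^{s_3-s'}\|\phi\|_{C^d}\|f\|_{\dot H^{s_3}},\qquad0\le s'\le s_3.
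\end{equation}
Decompose $G^{\reg}$ and $G^{\osc}$ into smooth pieces $G^{\reg}_R$ and $G_R^{\osc}$ supported where $\langle y\rangle\approx R$ and $|y|\le 2R$, for dyadic $R\geq1$. By \eqref{adm} and \eqref{loc},
\[
\|G_R^{\reg}f_\lo\|_{\cK^s}\lesssim R^{4\delta-\frac1p}\|f\|_{\cH^s},\qquad\|G_R^{\reg}f_\hi\|_{H^s}\lesssim R^{-\frac1p}\|f\|_{\cH^s}.
\]
Interpolating between $L^2$ and $H^d$, multiplication by $G_R^{\osc}$ has norm $O(R^{s-2s_c-1/p})$ on $H^s$. Also $\|\chi_{2R}f\|_{H^s}\lesssim R^{s_3}\|f\|_{\cH^s}$ by \eqref{loc}. Hence
\[
\|G_R^{\osc}f\|_{H^s}\lesssim R^{6\delta-\frac1p}\|f\|_{\cH^s}.
\]
All three exponents are at most $-2\delta$, and summation in $R$ proves (ii).

(iii) We have $\|G_R^{\reg}\|_{\dot H^{s_3}}\lesssim R^{-3\delta}$ and $\|GG_R^{\osc}\|_{H^s}\lesssim R^{s-s_c-1/p}$. So $G^{\reg}$ and $GG^{\osc}$ belong to $\cH^s$. Now apply (ii) to
\[
N(G)=G^p\bar G^p\cdot G^{\reg}+G^{p-1}\bar G^p\cdot GG^{\osc}.\qedhere
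\]
\end{proof}

Let $I_n=[-n-1,-n]$ for $n\geq0$, and put
\[
\|z\|_{s,n}=\|z\|_{L^\infty(I_n;\cH^s)}+\|z\|_{L^{2p}(I_n;L^\infty)}.
\]
The difference $N(G+z)-N(G)$ is a sum of monomials of degree $2p+1$ in $G,\bar G,z,\bar z$, each containing $z$ or $\bar z$. Lemma \ref{lemprod} bounds each of them in $\cK^s$ with at most $2p$ factors $\|z\|_{L^\infty}$. By H\"older's inequality in time, if $\|z\|_{s,n},\|z'\|_{s,n}\le1$, then
\begin{align}
\|N(G+z)-N(G)\|_{L^1(I_n;\cK^s)}&\lesssim\|z\|_{s,n},\label{NL1}\\
\|\cN(z)-\cN(z')\|_{L^1(I_n;\cK^s)}&\lesssim\big(\|z\|_{s,n}+\|z'\|_{s,n}\big)\|z-z'\|_{s,n}.\label{NL2}
\end{align}
Also $\cV$ is bounded from $\cH^s$ to $\cK^s$.

\subsection{Exponential dichotomies}
The group generated by $\cL-\cV$ is
\[
S_0(\tau)f(y)=e^{a\tau}\big(e^{\frac i2(e^{2\tau}-1)\Delta}f\big)(e^\tau y),\qquad\|S_0(\tau)f\|_{\dot H^s}=e^{(s-s_c)\tau}\|f\|_{\dot H^s}.
\]
The pair $(2p,d/s_c)$ is Strichartz admissible \cite{KT}, and $W^{s,d/s_c}\subset L^\infty$ for $s>s_c$. Applying this to $f_\hi$, and Bernstein's inequality to $f_\lo$, we get
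\begin{equation}\label{stri}
\|S_0(\cdot)f\|_{L^{2p}([0,1];L^\infty)}\lesssim\|f\|_{\cH^s},\qquad s\in[s_1,s_3].
\end{equation}
Since $\cV$ is bounded on $L^2$ and on $\dot H^s$, the group $S(\tau)$ is defined on both spaces. The two definitions agree on $H^s$.

\begin{lemma}\label{lemspec}
Let $s\in[s_1,s_3]$. Off the circle of radius $e^{s-s_c}$, the spectrum of $S(1)$ on $\dot H^s$ consists of isolated eigenvalues of finite algebraic multiplicity. If $G$ is unstable, the spectral radius of $S(1)$ on $\dot H^s_{\rm rad}$ is at least $e$.
\end{lemma}

\begin{proof}
We first show that
\[
S(1)-S_0(1)=\int_0^1S(1-\tau)\cV S_0(\tau)\ud\tau
\]
is compact. By Lemma \ref{lemprod}(ii), $\cV\chi_R\to\cV$ in operator norm on $\dot H^s$. So it suffices to prove that $\chi_RS_0(\cdot)f_n\to0$ in $L^2([0,1];H^s)$ when $f_n\rightharpoonup0$ in $\dot H^s$. This sequence tends to $0$ in $L^2([0,1];L^2)$, by Rellich's theorem and dominated convergence. It is bounded in $L^2([0,1];H^{s+1/2})$. For the low frequencies this is clear. For the high frequencies it is the local smoothing estimate \cite{CS}, by which $f\mapsto\phi e^{it\Delta}f$ maps $H^s$ to $L^2_{t,\rm loc}H^{s+1/2}$ for $\phi\in C_c^\infty$. Interpolation gives the claim.

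The difference $S(-1)-S_0(-1)$ is then compact too, and $\|S_0(\pm1)\|=e^{\pm(s-s_c)}$. The analytic Fredholm theorem, applied to $S(1)$ and to $S(-1)$, proves the first assertion.

Suppose the spectral radius on $\dot H^s_{\rm rad}$ is less than $e$. Then $\|S(\tau)f\|_{\dot H^s}\lesssim_fe^\tau$ for $f\in H^s_{\rm rad}$ and $\tau\geq0$. As $G$ vanishes at infinity, $\|\cV z\|_{L^2}\le\|z\|_{L^2}+C\|z\|_{\dot H^s}$. Since $\|S_0(\tau)\|_{L^2\to L^2}=e^{-s_c\tau}$ and $s_c>1$, Duhamel's formula and Gronwall's inequality give $\|S(\tau)f\|_{L^2}\lesssim_fe^\tau$. If $\Lambda S(\tau)=e^{\sigma\tau}\Lambda$ with $\Re\sigma>1$, this forces $\Lambda f=0$. By density $\Lambda=0$, so $G$ is not unstable.
\end{proof}

For functions on $(-\infty,0]$ we use the norms
\[
\|z\|_{Z^{s,\gamma}}=\sup_{n\geq0}e^{\gamma n}\big(\|z\|_{C(I_n;\dot H^s)}+\|z\|_{L^{2p}(I_n;L^\infty)}\big),\qquad\|g\|_{X^{s,\gamma}}=\sup_{n\geq0}e^{\gamma n}\|g\|_{L^1(I_n;\dot H^s)}.
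\]

\begin{proposition}\label{dicho}
Let $s\in[s_1,s_3]$, and suppose that the circle of radius $e^\gamma$ avoids the spectrum of $S(1)$ on $\dot H^s$. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. For $g\in X^{s,\gamma}$ set
\[
\mathcal Gg(\tau)=\int_{-\infty}^\tau S(\tau-\tau')(1-\Pi)g(\tau')\ud\tau'-\int_\tau^0S(\tau-\tau')\Pi g(\tau')\ud\tau'.
\]
For every $\xi\in\operatorname{Ran}\Pi$, the function $z=S(\cdot)\xi+\mathcal Gg$ solves $\partial_\tau z=\cL z+g$, and
\[
\Pi z(0)=\xi,\qquad\|z\|_{Z^{s,\gamma}}\lesssim\|\xi\|_{\dot H^s}+\|g\|_{X^{s,\gamma}}.
\]
If $\gamma<s-s_c$, then $\operatorname{Ran}\Pi$ has finite codimension.
\end{proposition}

\begin{proof}
The projection $\Pi$ is real and commutes with $S(\tau)$. The spectral radius formula gives $\eta>0$ such that
\[
\|S(\tau)\Pi\|\lesssim e^{(\gamma+\eta)\tau}\quad(\tau\le0),\qquad\|S(\tau)(1-\Pi)\|\lesssim e^{(\gamma-\eta)\tau}\quad(\tau\geq0).
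\]
Splitting the integrals into unit intervals and summing geometric series gives the $\dot H^s$ bound. On each $I_n$, write Duhamel's formula for $S_0$ with the source $\cV z+g$. Then \eqref{stri} and Minkowski's inequality give the $L^{2p}L^\infty$ bound. The last assertion follows from Lemma \ref{lemspec}.
\end{proof}

\section{Exact solutions}\label{exact}

In the variables \eqref{simvar}, the half line $\tau\le0$ corresponds to $0<t\le\frac12$. Let $\tilde I_n$ be the interval of times $t$ corresponding to $I_n$. To a solution $z$ of \eqref{eqz} we associate
\[
w(t,x)=\ell^{-a}z(\tau,y),\qquad\text{so that}\qquad\|w(t)\|_{\dot H^s}=\ell^{s_c-s}\|z(\tau)\|_{\dot H^s}.
\]
Since $\mathrm dt=\ell^2\ud\tau$, source terms transform according to
\begin{equation}\label{scal}
\|\ell^{-a-2}g(\tau,x/\ell)\|_{L^1(\tilde I_n;\dot H^s)}\approx e^{(s-s_c)n}\|g\|_{L^1(I_n;\dot H^s)}.
\end{equation}
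Everything below can be carried out either in the full function spaces or in their radial subspaces.

\subsection{Prescribing the solution away from the singular time}
The next result will be applied to $\bar F$, with time reversed.

\begin{proposition}\label{before}
Let $G$ be an admissible forward profile. There is a finite dimensional real vector space $\mathsf E\subset C_c^\infty$ with the following property. If $\varepsilon=\|z_*\|_{\dot H^{s_2}\cap\dot H^{s_3}}$ is small, then \eqref{eqz} has a solution $z$ on $(-\infty,0]$ such that $z(0)-z_*\in\mathsf E$ and $w$ extends to an element of $C([0,\frac12];\dot H^{s_2})$. Moreover
\[
\|z\|_{Z^{s_3,2\delta}}+\|w(0)\|_{\dot H^{s_2}}\lesssim\varepsilon.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lemspec}, we can choose $\gamma\in(2\delta,3\delta)$ so that Proposition \ref{dicho} applies with $s=s_3$. The range of $\Pi$ has finite codimension and $C_c^\infty$ is dense in $\dot H^{s_3}$. So the range has a complement $\mathsf E\subset C_c^\infty$. Let $\Pi_{\mathsf E}$ be the projection onto $\operatorname{Ran}\Pi$ along $\mathsf E$. By \eqref{NL2}, the map
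\[
z\mapsto S(\cdot)\Pi_{\mathsf E}\big(z_*-\mathcal G\cN(z)(0)\big)+\mathcal G\cN(z)
\]
is a contraction on a ball of radius $C\varepsilon$ in $Z^{s_3,\gamma}$. Its fixed point solves \eqref{eqz}, and $\Pi_{\mathsf E}(z(0)-z_*)=0$. Thus $z(0)-z_*\in\mathsf E$. All norms on $\mathsf E$ are equivalent, so $w(\frac12)=z(0)$ is $O(\varepsilon)$ in $\dot H^{s_2}$.

The function $w$ solves the free Schr\"odinger equation with the source corresponding to $N(G+z)-N(G)$. By \eqref{NL1} and \eqref{scal}, the norm of this source in $L^1((0,\frac12);\dot H^{s_2})$ is at most
\[
C\varepsilon\sum_{n\geq0}e^{(2\delta-\gamma)n}\lesssim\varepsilon.
\]
Duhamel's formula from $t=\frac12$ completes the proof.
\end{proof}

\subsection{Prescribing the solution at the singular time}
\begin{proposition}\label{after}
Let $G$ be an unstable admissible forward profile, and let $w_0$ be small in $\dot H^{s_2}$. Then \eqref{eqz} has solutions $z_\theta$ on $(-\infty,0]$, $0\le\theta\le1$, with pairwise distinct values at $\tau=0$, such that
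\[
\|z_\theta\|_{s_1,n}\le e^{-\delta n}\quad(n\geq0),\qquad\lim_{t\downarrow0}\|w_\theta(t)-e^{it\Delta}w_0\|_{\dot H^{s_1}}=0.
\]
\end{proposition}

\begin{proof}
Let $z^0(\tau,y)=\ell^a(e^{it\Delta}w_0)(\ell y)$. It solves $\partial_\tau z^0=(\cL-\cV)z^0$. By scaling and \eqref{stri},
\begin{equation}\label{free}
\|z^0\|_{s_1,n}\lesssim e^{-2\delta n}\|w_0\|_{\dot H^{s_2}}.
\end{equation}
We look for $z=z^0+\tilde z$ with $\tilde z$ in the less regular space $\dot H^{s_1}$. In that space the decay rate in \eqref{free} lies beyond the essential spectrum. Choose $\gamma\in(\delta,2\delta)$ so that Proposition \ref{dicho} applies with $s=s_1$. By Lemma \ref{lemspec}, $\operatorname{Ran}\Pi$ contains a vector $\xi\neq0$, which we take small. Consider
\[
\tilde z=\theta S(\cdot)\xi+\mathcal G\big(\cV z^0+\cN(z^0+\tilde z)\big).
\]
Since $\cV$ maps $\cH^{s_1}$ to $\dot H^{s_1}$, estimate \eqref{free} gives $\|\cV z^0\|_{X^{s_1,\gamma}}\lesssim\|w_0\|_{\dot H^{s_2}}$. By \eqref{NL2} and \eqref{free}, the right side is a contraction on a small ball of $Z^{s_1,\gamma}$. Call the fixed point $\tilde z_\theta$. Then $z_\theta=z^0+\tilde z_\theta$ solves \eqref{eqz} and obeys the stated bound. The values at $\tau=0$ are distinct because $\Pi\tilde z_\theta(0)=\theta\xi$. Finally,
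\[
\|w_\theta(t)-e^{it\Delta}w_0\|_{\dot H^{s_1}}=\ell^{-\delta}\|\tilde z_\theta(\tau)\|_{\dot H^{s_1}}\lesssim\ell^{\gamma-\delta}\to0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $a,c,F,G_1,\dots,G_J$ be given by Proposition \ref{profiles}. We work on $I=[-\frac12,\frac12]$, and translate and rescale at the end.

\smallskip
{\bf Step 1. Gluing.}
Let $\varphi\in C_c^\infty$ and $\varphi_\varrho=\varrho^{1/p}\varphi(\varrho\,\cdot)$. For the radial statement take $\varphi=0$ and work in the radial subspaces. Put
\[
z_*=-(1-\chi_R)\bar F+\overline{\varphi_\varrho}.
\]
Since $F$ is non-oscillatory,
\[
\|z_*\|_{\dot H^{s_2}\cap\dot H^{s_3}}\lesssim R^{-2\delta}+\varrho^{2\delta}\|\varphi\|_{H^{s_3}}.
\]
This is as small as we wish for $R$ large and $\varrho$ small. Apply Proposition \ref{before} to the forward profile $\bar F$, and transform the result by $\psi(t)\mapsto\overline{\psi(-t)}$. We obtain a solution $\psi$ on $[-\frac12,0)$ with
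\begin{equation}\label{data}
\psi(-\tfrac12)=\chi_RF+\varphi_\varrho+\mathsf h\in C_c^\infty,
\end{equation}
where $\mathsf h$ is a small element of a fixed finite dimensional space. By \eqref{trace},
\[
\psi(t)\to c|x|^{-a}+w_0\quad\text{in $\mathcal S'$ as }t\uparrow0,
\]
with $w_0$ small in $\dot H^{s_2}$. Apply Proposition \ref{after} to this $w_0$ and to each $G_j$. It gives solutions $\psi_{j,\theta}$ on $(0,\frac12]$ with the same limit in $\mathcal S'$ as $t\downarrow0$. Extend each of them by $\psi$ to negative times. In Steps 2 and 3, $\psi$ denotes any one of the resulting functions in $C(I;\mathcal S')$.

\smallskip
{\bf Step 2. Regularity.}
By Lemma \ref{lemprod}(iii), \eqref{NL1} and \eqref{scal}, for $s_{-1}\le s<s_c$,
\[
\|N(\psi)\|_{L^1(I;\dot H^s)}\lesssim\sum_{n\geq0}e^{(s-s_c)n}<\infty.
\]
The function
\[
e^{-it\Delta}\psi(t)-i\int_{-1/2}^te^{-it'\Delta}N(\psi(t'))\ud t'
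\]
is continuous in $\mathcal S'$ and constant on each side of $t=0$. So Duhamel's formula holds on all of $I$. In view of \eqref{data}, $\psi\in C(I;\dot H^s)$ for $s_{-1}\le s<s_c$.

By scale invariance, $\int\|\psi\|_{L^\infty}^{2p}\ud t$ is bounded over each interval $\pm\tilde I_n$, uniformly in $n$. The lengths of these intervals decay geometrically, so H\"older's inequality gives
\[
\psi\in L^q(I;L^\infty)\quad\text{for all }q<2p.
\]
We now descend to $L^2$. Choose $k\in\mathbb N^\ast$ with $\eta:=s_{-1}/k\le1$. The fractional Leibniz rule \cite{GO} and Sobolev's inequality give
\[
\|N(\psi)\|_{\dot H^s}\lesssim\|\psi\|_{L^{2pd/\eta}}^{2p}\|\psi\|_{\dot H^{s+\eta}},\qquad 0\le s\le s_{-1}-\eta.
\]
We have $\dot H^{s_{-1}}\subset L^{q_*}$ with $q_*<dp<2pd/\eta$. Interpolating between $L^{q_*}$ and $L^\infty$ bounds the first factor by $C\|\psi\|_{L^\infty}^q$ for some $q<2p$, which is integrable on $I$. Thus $\psi\in C(I;\dot H^{s+\eta})$ implies $N(\psi)\in L^1(I;\dot H^s)$, and then $\psi\in C(I;\dot H^s)$ by Duhamel's formula. After $k$ steps we reach $s=0$. This proves (i).

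\smallskip
{\bf Step 3. Conservation laws.}
By (i), $\psi\in C(I;H^1\cap L^{2p+2})$ and $N(\psi)\in L^1(I;H^1\cap L^{2p+2})$. Mass conservation follows from $\Re\langle iN(\psi),\psi\rangle=0$. For the energy, let $\psi_\epsilon$ and $N_\epsilon$ be spatial mollifications of $\psi$ and $N(\psi)$. Then
\[
\frac{\mathrm d}{\mathrm dt}E(\psi_\epsilon)=-\Re\big\langle N(\psi_\epsilon)-N_\epsilon,\,i(\Delta\psi_\epsilon+N_\epsilon)\big\rangle.
\]
On a compact time interval not containing $0$ we have $\psi\in L^{2p}L^\infty$. There $N(\psi_\epsilon)-N_\epsilon\to0$ in $L^1H^1$ and in $L^\infty L^{\frac{2p+2}{2p+1}}$. Meanwhile $\Delta\psi_\epsilon$ is bounded in $L^\infty H^{-1}$, and $N_\epsilon$ is bounded in $L^1L^{2p+2}$. So $E(\psi(t))$ is constant on each side of $0$. It is continuous on $I$, hence constant on $I$.

\smallskip
{\bf Step 4. Blowup and branching.}
On compact subintervals of $[-\frac12,0)$ we have $\psi\in CL^2\cap L^{2p}L^\infty$. By \eqref{U} and the continuation criterion, $\psi$ is the classical solution with datum \eqref{data} on $[-\frac12,0)$.

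In Propositions \ref{before} and \ref{after}, $z(\tau)\to0$ in $\cH^{s_1}\subset L^2_{\rm loc}$ as $\tau\to-\infty$. This gives the limits in (ii) and (iii). Since $F\ne0$, the first limit implies $\|\psi(t)\|_{L^\infty}\gtrsim|t|^{-1/(2p)}$ as $t\uparrow0$. So the classical solution blows up at $t=0$.

Branches with different $j$ have different limiting profiles. Branches with the same $j$ and different $\theta$ differ at $t=\frac12$. By \eqref{U} on compact subintervals of $(0,\frac12]$, any two branches differ at every $t\in(0,\frac12]$. This proves (ii) and (iii).

\smallskip
{\bf Step 5. Density.}
Replace $\psi$ by $\varrho^{-1/p}\psi(\varrho^{-2}t-\frac12,x/\varrho)$. Then $T=\varrho^2/2$, the profiles change by a constant phase, and
\[
\psi_0=\varphi+\varrho^{-\frac1p}(\chi_RF+\mathsf h)(\cdot/\varrho).
\]
Keep $R$ fixed and let $\varrho\to0$. The correction $\mathsf h$ stays bounded in a finite dimensional space. Hence, for $0\le s<s_c$,
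\[
\|\psi_0-\varphi\|_{H^s}\lesssim_R\varrho^{s_c-s}\to0.
\]
Since $\varphi\in C_c^\infty$ was arbitrary, the theorem follows. \qed

\end{document}
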